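# Deterministic localization of all eigenvalues of linear and nonlinear problems in nearly matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every complex $n\times n$ matrix of norm at most one can be diagonalized deterministically, with backward error $\delta$, in $O(n^\tau\operatorname{polylog}(1/\delta))$ bit operations. Here $\tau$ is any number above the exponent of matrix multiplication. The eigenvector condition number and the reciprocal eigenvalue gap of the output are polynomial in $n/\delta$. Within the same bound we localize all eigenvalues in a disc of an arbitrary analytic matrix function.

## 1. Introduction

Bindel and Hood [3] localize the eigenvalues of an analytic matrix function $T$ by comparing it with a simpler problem. Their aim is to count eigenvalues and to recognize spurious approximations. Write
$$\Lambda_\delta(T)=\{z:\sigma_{\min}(T(z))<\delta\}.$$
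They prove the following [3, Theorem 4.4]. Suppose $E$ is analytic and $\|E\|<\delta$ on the closure of a bounded component of $\Lambda_\delta(T)$, and that this closure lies in the domain. Then $T$ and $T+E$ have equally many eigenvalues in that component.

This leaves open whether a comparison problem with well separated, well conditioned eigenvalues can always be found and solved, and at what cost. We show that it can be done deterministically, at nearly the cost of one matrix product. The main difficulty is already present in the linear case.

Let $\omega$ be the exponent of matrix multiplication. Norms are spectral norms.

**Theorem 1.** For every $\tau>\omega$ there are a constant $C$ and a deterministic algorithm with the following property. Given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$, and $0<\delta\le1/2$, it returns a matrix $V$ and a diagonal matrix $D$, with dyadic entries, such that
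$$\|A-VDV^{-1}\|\le\delta,\qquad \|V\|,\|V^{-1}\|\le(n/\delta)^C,\qquad \min_{i\ne j}|D_{ii}-D_{jj}|\ge(\delta/n)^C.$$
It reads $O(\log(n/\delta))$ bits of each entry and uses $O(n^\tau\log^C(2/\delta))$ bit operations.

**Theorem 2.** Fix $\tau>\omega$ and $\varrho>1$. There are a constant $C$ and a deterministic algorithm with the following property. Let $T$ be an analytic $n\times n$ matrix function with $\|T(z)\|\le1$ for $|z|<\varrho$. Let $0<\delta\le1/2$ and $\gamma=(\delta/n)^C$. From $O(\log(2/\delta))$ values of $T$, in $O(n^\tau\log^C(2/\delta))$ bit operations, the algorithm finds numbers $\lambda_j$ and vectors $v_j,w_j$ such that:

1. The $\lambda_j$ are exactly the eigenvalues of a matrix polynomial $\widetilde T$ with $\|T-\widetilde T\|<\delta$ on $|z|\le1$. They are simple and at least $\gamma$ apart.
2. We have $\widetilde T(z)^{-1}=\sum_j v_jw_j^*/(z-\lambda_j)$ and $\sum_j\|v_j\|\|w_j\|\le1/\gamma$.
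3. Every $\lambda_j$ in the unit disc lies in $\Lambda_\delta(T)$. Every component of $\Lambda_\delta(T)$ whose closure lies in the open unit disc contains exactly as many $\lambda_j$ as eigenvalues of $T$, counted with multiplicity.

The values of $T$ are read, and the vectors are returned, to $O(\log(n/\delta))$ bits.

Nothing is assumed about multiplicities, conditioning or the number of eigenvalues. By parts 1 and 2, the pseudospectrum $\Lambda_{\gamma^2/2}(\widetilde T)$ lies in disjoint discs, one per eigenvalue. This is called *pseudospectral shattering*.

### Previous results

- Banks, Garza-Vargas, Kulkarni and Srivastava [2] gave a **randomized** diagonalization algorithm in nearly matrix multiplication time with polylogarithmic precision. See [8] for pencils and [7] for the Schur form with logarithmic precision; both are also randomized. Deterministic shattering was posed as an open problem in [2, §6] and [1, Problem 3.1].
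- Colbrook [6] recently obtained deterministic shattering in $O(n^3\operatorname{polylog}(n/\delta))$ **exact real operations**, each of unit cost whatever the length of its operands. His bound on the ratio of condition number to gap is $O((n/\delta)^{20/3})$.
- Sobczyk [14] gave deterministic diagonalization in nearly matrix multiplication time for **Hermitian** matrices in exact arithmetic.
- The deterministic **bit** complexity bounds I know for general matrices come from algorithms with forward error guarantees. They are roughly $n^{\omega+1}$ for eigenvalues alone [12] and $n^{\omega+3}$ for the Jordan form [9].
- Linearization and contour methods for analytic $T$ are surveyed in [10]. A randomized version of Theorem 2 follows from [2] and the reduction in §8.

Theorem 1 removes the randomness from [2]. Compared with [6], it lowers the exponent from $3$ to any $\tau>\omega$ and counts bit operations. To my knowledge it is the first deterministic subcubic bound for shattering general matrices in either model. The constant $C$ is very large, and the algorithm is not proposed for practical use.

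### Method

We split the spectrum into pieces smaller by a factor $K\approx n^{1/q}$, so the recursion has bounded depth. Two new procedures make this possible. The first (§§4–5) perturbs a matrix until its resolvent is polynomially bounded on a family of circles. It handles far more sample points than it has time to visit. The second (§6) breaks up eigenvalue clusters by increasing a logarithmic energy.

The regularized determinant and its measure come from the theory of the Brown measure [4]. The idea of increasing the discriminant, of which our energy is a regularized analogue, is Colbrook's [6].

## 2. Conventions and primitives

In §§2–7 fix $\tau\in(\omega,3]$ and an integer $q\ge5$. Constants in $O(\cdot)$ may depend on them. In contrast, $\operatorname{poly}(K)$ denotes a bound $K^c$ with **$c$ independent of $q$**.

Let $K$ be a power of two, sufficiently large in terms of $q$ and $\tau$. Until the proof of Theorem 1, the input has order $k$ and norm at most $3/2$, and
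$$k\le K^q,\qquad e^{-K}\le\delta\le1/K.$$
Its perturbations will all have norm at most $2$. Call $x>0$ *admissible* if $x\ge\delta^{O(1)}$. Then $\log(1/x)\le O(K)$, which is much smaller than $K^2$. A computation is *fast* if it uses $k^\tau\operatorname{poly}(K)$ bit operations. An *isometry* is a matrix with orthonormal columns.

**Primitives.** Integer matrices with $p$-bit entries can be multiplied exactly in $O(k^\tau(p+\log k)^2)$ bit operations. Besides sums, products and elementary scalar functions, we use inverses, and $H^{-1/2}$ and $\log\det H$ for positive definite $H$. The arguments, and their inverses where relevant, always have norm at most $e^{\operatorname{poly}(K)}$.

Each primitive is then fast to $\operatorname{poly}(K)$ bits. After scaling so that $H\le I$, the iteration $Y\mapsto Y(3I-HY^2)/2$ from $Y=I$ gives $H^{-1/2}$ in $\operatorname{poly}(K)$ steps. Next, $M^{-1}=(M^*M)^{-1}M^*$. Finally, $\log\det H$ is obtained by recursing independently on the leading half-size block and its Schur complement.

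**Rounding.** We describe the algorithms in exact arithmetic. Every decision is a comparison, a rounding, or the choice of a nearly extreme value. Each has a tolerance of at least $e^{-\operatorname{poly}(K)}$, within which any outcome is acceptable.

Once the outcomes are fixed, the computation is a circuit of primitives of depth $\operatorname{poly}(K)$. Each gate is $e^{\operatorname{poly}(K)}$-Lipschitz within distance $e^{-\operatorname{poly}(K)}$ of its arguments. By induction on the depth, a computation with $\operatorname{poly}(K)$ bits follows the exact run with the same decisions, to any required accuracy $e^{-\operatorname{poly}(K)}$. This precision is included in all costs.

**Lemma 2.1.** Let $H$ be Hermitian and $a<b$, with $\|H\|,|a|,|b|,(b-a)^{-1}\le e^{\operatorname{poly}(K)}$. A fast computation finds $\theta\in(a,b)$ and an isometry onto the spectral subspace of $H$ for eigenvalues above $\theta$.

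*Proof.* Suppose an open interval contains $\nu$ eigenvalues. Divide it into four intervals $(c-2w,c+2w)$. For each, compute
$$\operatorname{tr}\big(I+((H-c)/w)^{2p}\big)^{-1},\qquad p=\lceil\log_4(100k)\rceil.$$
This is at least half the number of eigenvalues in $[c-w,c+w]$. It is at most $1/100$ plus the number in $(c-2w,c+2w)$. Choose the smallest value to within $1/100$. Then $(c-w,c+w)$ contains at most $\nu/2+1/25$ eigenvalues, hence at most $\nu/2$.

After $O(\log 2k)$ rounds we have $\theta$ at distance at least $(b-a)(2k)^{-O(1)}$ from the spectrum. So we can compute $J=\operatorname{sign}(H-\theta)$ and $\Pi=(I+J)/2$.

To find a basis, let $Z=\operatorname{diag}(I,-I)$ with blocks of nearly equal size. The matrix $G=(JZ+ZJ)/2$ is block diagonal and commutes with $J$ and $Z$. As above, find $t\in(-1/2,1/2)$ away from its spectrum. Then $J'=Z\operatorname{sign}(G-t)$ is a block diagonal Hermitian involution, and
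$$(J-J')^2=2I-2G\operatorname{sign}(G-t)\le3I.$$
Thus $\Pi'=(I+J')/2$ satisfies $\|\Pi-\Pi'\|\le\sqrt3/2$. Recursing on its two blocks gives an isometry $U$ onto its range. The matrix $Y=\Pi U$ spans the range of $\Pi$ and has singular values at least $1/2$. Return $Y(Y^*Y)^{-1/2}$. ∎

## 3. The regularized determinant

Let $n_s(M)$ be the number of eigenvalues of $M^*M$ below $s^2$, and put
$$\Phi_\varepsilon(M)=\tfrac12\log\det(M^*M+\varepsilon^2I).$$
For $\varepsilon>0$ this function is $(k/\varepsilon)$-Lipschitz on matrices of order $k$. For square $M$ write
$$P=(MM^*+\varepsilon^2I)^{-1},\qquad Q=(M^*M+\varepsilon^2I)^{-1},\qquad g_M(X,Y)=\varepsilon^2\operatorname{tr}(PXQY^*).$$
The form $g_M$ is an inner product.

**Lemma 3.1.** We have
$$\operatorname*{avg}_{|t|=1}\Phi_\varepsilon(M+tX)\ge\Phi_\varepsilon(M)+\Phi_1(\varepsilon P^{1/2}XQ^{1/2}).$$
The complex Hessian of $\Phi_\varepsilon$ at $M$ is $g_M/2$.

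*Proof.* Put $F=Q^{1/2}M^*XQ^{1/2}$ and $G=\varepsilon P^{1/2}XQ^{1/2}$. Then
$$\begin{pmatrix}Q^{1/2}M^*&\varepsilon Q^{1/2}\\ \varepsilon P^{1/2}&-P^{1/2}M\end{pmatrix}\begin{pmatrix}M+tX\\ \varepsilon I\end{pmatrix}Q^{1/2}=\begin{pmatrix}I+tF\\ tG\end{pmatrix},$$
and the first factor is unitary. Hence
$$\Phi_\varepsilon(M+tX)-\Phi_\varepsilon(M)=\tfrac12\log\det\big((I+tF)^*(I+tF)+|t|^2G^*G\big).$$
Near $t=0$ this is $\log|\det(I+tF)|+\frac12|t|^2\|G\|_F^2+O(|t|^3)$, which gives the Hessian.

On $|t|=1$, replace $|t|^2$ by $1$. By Cauchy–Binet, the resulting function of $t$ is the logarithm of the norm of a holomorphic vector. It is therefore subharmonic, and its mean is at least its value $\Phi_1(G)$ at $0$. ∎

An *$m$-coset* is a set $\{t:t^m=w\}$ with $|w|=1$.

**Lemma 3.2.** Let $M(t)=X+tY$ have order $k$, with $\|M(t)\|\le L$ for $|t|=1$.

(a) The sums of $n_s(M(t))$ over any two $m$-cosets differ by at most $k$.

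(b) The averages of $\Phi_\varepsilon(M(t))$ over an $m$-coset and over the unit circle differ by at most $(k/m)\log(1+L/\varepsilon)$.

*Proof.* Let $S_w$ be the cyclic shift of order $m$ with corner entry $w$. The matrix $I\otimes X+S_w\otimes Y$ is unitarily similar to $\bigoplus_{t^m=w}M(t)$. Changing $w$ changes it by rank at most $k$, so interlacing gives (a).

Averaging over $w$ shows that the coset and circle averages of $n_s$ differ by at most $k/m$. With $f(s)=\frac12\log(s^2+\varepsilon^2)$ we have $\Phi_\varepsilon=kf(L)-\int_0^Ln_sf'(s)\,ds$. This gives (b). ∎

**Lemma 3.3.** Let $H(t)=H_0+tH_1+\bar tH_1^*$ be positive definite on $|t|=1$, with $\|H(t)^{\pm1}\|\le e^{\operatorname{poly}(K)}$. Let $m\le K^{O(1)}$ be a power of two. The sums of $H(t)^{-1}$ and $\log\det H(t)$ over an $m$-coset can be computed fast.

*Proof.* We use cyclic reduction [5]. Rotate so that $w=1$. The matrix $\bigoplus H(t)$ is unitarily similar to the block circulant
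$$I\otimes H_0+S_1\otimes H_1+S_1^*\otimes H_1^*.$$
Each diagonal block of its inverse is $m^{-1}\sum H(t)^{-1}$. Eliminating alternate blocks gives a circulant of the same form with $m/2$ blocks and coefficients
$$H_0-H_1H_0^{-1}H_1^*-H_1^*H_0^{-1}H_1,\qquad -H_1H_0^{-1}H_1.$$
This preserves the diagonal block of the inverse and the spectral bounds. It divides the determinant by $(\det H_0)^{m/2}$. Repeat $\log_2m$ times. ∎

## 4. Removing small singular values at many points

Consider at most $K^6$ circles $|z-c|=s$, all contained in $|z|\le30$. Let $m=K^\ell$ with $\ell=O(1)$. The *$m$ nodes* of a circle are the points $c+st$ with $t^m=1$. Let $\mathcal Z$ be the list of all nodes, and put
$$N_\sigma(B)=\sum_{z\in\mathcal Z}n_\sigma(B-z).$$
The algorithm never enumerates $\mathcal Z$.

**Proposition 4.1.** Given $A$ and an admissible $\eta\le\delta$, a fast computation finds $A'$ and an admissible $\sigma$ such that $\|A'-A\|\le\eta$ and $N_\sigma(A')=0$.

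In the next three lemmas, $\sigma\le(kmK^8)^{-1}$ is admissible, and
$$R\le kK^7,\qquad a=2\ell+1,\qquad \varepsilon=\sigma^{4a+6},\qquad \varepsilon'=\varepsilon\sigma^{-a}.$$

**Lemma 4.2.** Suppose $N_{\sigma/2}(B)\le R$. A fast computation finds isometries $U_z,V_z\in\mathbb C^{k\times r_z}$ for $z\in\mathcal Z$ such that
$$\|U_z^*(B-z)\|\le\varepsilon',\qquad \|(B-z)V_z\|\le\varepsilon',\qquad N_\varepsilon(B)\le\sum_z r_z\le R.$$
Only nodes with $r_z>0$ are listed.

*Proof.* For each circle, form the tree in which a coset is divided into $K$ subcosets, down to single nodes at depth $\ell$. For a vertex $Z$, put $R_Z=\sum_{z\in Z}n_{\sigma/2}(B-z)$.

A vertex at depth $i$ receives an isometry $W$ with the following property: for every $z\in Z$, the matrix $M_z=(B-z)W$ has at least $n_\varepsilon(B-z)$ singular values at most $\varepsilon_i=\varepsilon\sigma^{-2i}$. At the root, $W=I$. We keep $W$ in factored form and store the coefficients of $M_z^*M_z$, which has the form in Lemma 3.3.

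At an internal vertex compute
$$G=\sum_{z\in Z}\varepsilon_i^2(M_z^*M_z+\varepsilon_i^2I)^{-1}.$$
Since $n_{\sigma/2}(M_z)\le n_{\sigma/2}(B-z)$, the matrix $G$ is the sum of a matrix of rank at most $R_Z$ and one of norm at most $4m\varepsilon_i^2/\sigma^2$. Apply Lemma 2.1 with threshold $\theta$ between $5m\varepsilon_i^2/\sigma^2$ and $6m\varepsilon_i^2/\sigma^2$. It gives an isometry $Y$ with at most $R_Z$ columns.

Let $\Pi_z$ project onto the right singular vectors of $M_z$ with singular values at most $\varepsilon_i$. Then $\Pi_z\le2G$, so $\|(I-YY^*)\Pi_z\|^2\le2\theta$. A unit vector $x$ in its range therefore satisfies
$$\|Y^*x\|\ge\tfrac12,\qquad \|M_zYY^*x\|\le\varepsilon_i+32\sqrt{2\theta}\le\tfrac12\varepsilon_{i+1}.$$
So $WY$ can be passed to the children. If $Y$ has no columns, discard the subtree.

At a leaf, Lemma 2.1 applied to $-M_z^*M_z$ gives $V_z$ with $\|(B-z)V_z\|\le2\varepsilon_\ell\le\varepsilon'$. Its number of columns lies between $n_\varepsilon(B-z)$ and $n_{\sigma/2}(B-z)$.

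The children of $Z$ work with matrices of order at most $R_Z$, and $\sum R_Z^\tau\le R^\tau$ at each depth. The same estimate covers multiplying out the factors from the leaves upward, because the leaves below $Z$ have at most $R_Z$ columns in total. The work at each root is fast. Repeat for $(B-z)^*$ to get $U_z$, and drop columns to make the sizes agree. ∎

**Lemma 4.3.** Let $U_j,V_j\in\mathbb C^{k\times r_j}$ be isometries, with $r_j\ge1$ and $\rho=\sum r_j\le R$. A fast computation finds $X$ such that
$$\|X\|\le\rho,\qquad \sum_j\Phi_1(U_j^*XV_j)\ge\rho/4.$$

*Proof.* We use the method of conditional expectations. Maintain a partition of the indices into groups, and for each group $G$ a matrix $X_G=\sum_{j\in G}t_jU_jV_j^*$ with $|t_j|=1$. Put
$$\Theta=\sum_G\sum_{j\in G}\Phi_1(U_j^*X_GV_j).$$
For the partition into singletons, $\Theta=\frac12\rho\log2>\rho/3$.

Merge the groups in pairs, replacing $X_G,X_{G'}$ by $X_G+tX_{G'}$. Use the same unimodular $t$ for every pair, and leave an unpaired group unchanged. By Lemma 3.1, the mean over $t$ of each term of $\Theta$ is at least its old value. For $j\in G'$, divide the matrix by $t$ to see this.

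The new $\Theta$ is $\Phi_1$ of a block diagonal pencil in $t$, of order $\rho$ and norm at most $\rho$. By Lemma 3.2, choosing a nearly best $K$th root of unity loses $O(\rho\log K/K)$. After $O(\log K)$ rounds one group remains, and the total loss is below $\rho/12$.

To evaluate $\Theta$, precompute the block Gram matrices $(U_i^*U_j)$ and $(V_i^*V_j)$. In the first, delete blocks joining different groups and multiply block column $j$ by $t_j$. Its product with the second has the required diagonal blocks. ∎

**Lemma 4.4.** If $N_\sigma(A)\le R$, a fast computation finds $B$ with $\|B-A\|\le\sigma^2$ and $N_\varepsilon(B)\le R/K$.

*Proof.* Put $F(B)=\sum_{z\in\mathcal Z}\Phi_\varepsilon(B-z)$, which Lemma 3.3 evaluates. Note that $k|\mathcal Z|\le1/\sigma$. If $\|B-A\|\le\sigma^2$, then $N_{\sigma/2}(B)\le R$ and
$$F(B)-F(A)\le RK^2+1.\tag{1}$$
Indeed, each singular value of $A-z$ below $\sigma$ contributes at most $\log(1+\sigma^2/\varepsilon)\le K^2$, and every other one contributes at most $\sigma$.

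Start with $B=A$. Apply Lemma 4.2, and stop if $\rho=\sum r_z\le R/K$. Otherwise take $X$ from Lemma 4.3 and put
$$E=(2\varepsilon'^2/\varepsilon)X,\qquad\text{so that}\qquad \|E\|\le\beta:=\sigma^{2a+5}.$$
For $M=B-z$, both $\|U_z^*P^{-1/2}\|$ and $\|Q^{-1/2}V_z\|$ are at most $\sqrt2\varepsilon'$. So the singular values of $\varepsilon P^{1/2}EQ^{1/2}$ dominate those of $U_z^*XV_z$. Lemma 3.1 gives
$$\operatorname*{avg}_{|t|=1}F(B+tE)\ge F(B)+\rho/4.\tag{2}$$

We now show that few values of $t$ need to be tried. In singular bases write $\bigoplus_z(B-z)=M_1\oplus M_2$, where $M_2$ holds the singular values below $\sigma/2$. Its order is at most $R$. Let $E_{ij}$ be the corresponding blocks of $\bigoplus_zE$.

Block elimination of $M_1+tE_{11}$ uses factors within $O(\beta/\sigma)$ of the identity. The Schur complement is within $O(\beta^2/\sigma)$ of $M_2+tE_{22}$. Therefore, for $|t|=1$,
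$$F(B+tE)=\Phi_\varepsilon(M_1)+\Phi_\varepsilon(M_2+tE_{22})+O\Big(k|\mathcal Z|\Big(\frac\beta\sigma+\frac{\beta^2}{\sigma\varepsilon}\Big)\Big).$$
The error is $O(\sigma^2)$. By Lemma 3.2, the average over the $K^4$th roots of unity differs from the mean in (2) by at most $R/K^2+O(\sigma^2)$.

Since $\rho\ge\max(1,R/K)$, we can find one of these roots with $F(B+tE)\ge F(B)+\rho/8$. Replace $B$ by $B+tE$ and repeat. The first $8K^3+9$ steps would stay within $\sigma^2$ of $A$, and (1) allows at most $8K^3+8$ such steps. So the procedure stops. ∎

*Proof of Proposition 4.1.* Treat $K^i$ nodes per circle for $i=0,1,\dots,\ell$ in turn. For $i=0$ we have $N_\sigma\le kK^6$ for every $\sigma$. If $N_\sigma=0$ with $K^i$ nodes, Lemma 3.2(a) gives $N_\sigma\le kK^7$ with $K^{i+1}$ nodes. In both cases, $q+8$ applications of Lemma 4.4 bring the count below $1$.

There are $O(1)$ applications in all, and each replaces the threshold by a bounded power of itself. The final threshold is therefore admissible. Starting from $\sigma=\min(\eta,(kmK^8)^{-1})$ keeps the total perturbation below $\eta$. ∎

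## 5. Clearing whole circles

From now on $m=K^{2q+4}$. Define
$$J_\varepsilon(B;c,s)=\operatorname*{avg}_{|z-c|=s}\Phi_\varepsilon(B-z).$$
Jensen's formula gives $J_0(B;c,s)=\sum_\lambda\log\max(s,|\lambda-c|)$, summed over the eigenvalues of $B$.

**Lemma 5.1.** Let $s\le30$. Suppose $\sigma_{\min}(B-z)\ge\sigma$ at the $m$ nodes of $|z-c|=s$, where $\sigma\le1/m$ is admissible. Then every $B'$ with $\|B'-B\|\le\sigma^2$ satisfies
$$J_0(B';c,s)=\frac1m\sum_{\text{nodes}}\Phi_{\sigma^2}(B-z)+O(K^{-q-3}).$$

*Proof.* At each node, $\Phi_{\sigma^2}(B-z)=\Phi_0(B'-z)+O(k\sigma)$. Let $\lambda$ be an eigenvalue of $B'$. Let $\zeta$ be whichever of $(\lambda-c)/s$ and its reciprocal lies in the closed unit disc. Then
$$\frac1m\sum_{\text{nodes}}\log|\lambda-z|=\log\max(s,|\lambda-c|)+\frac1m\log|1-\zeta^m|.$$
The eigenvalue is at least $\sigma/2$ from every node, so $\zeta$ is at least $\sigma/120$ from every $m$th root of unity. If $|1-\zeta^m|=x\le1/2$, taking $m$th roots puts $\zeta$ within $2x$ of such a root. Hence $\sigma/240\le|1-\zeta^m|\le2$. The total error is $O(kK/m)$. ∎

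**Proposition 5.2.** Suppose we are given $B$, an admissible $\eta\le\delta$, and at most $K^4$ pairs $(c,h)$, with $|c|\le6$ and $h\le8$ admissible. A fast computation finds $A'$ with $\|A'-B\|\le\eta$, an admissible $\sigma$, and a radius $s\in[h,2h]$ for each pair, such that
$$\|(A'-z)^{-1}\|\le1/\sigma$$
on each whole circle $|z-c|=s$ and at the $m$ nodes of each circle $|z-c|=2h$.

*Proof.* For each pair we maintain an open interval, initially $(\log h,\log2h)$. After round $i$ it has length $K^{-i}\log2$ and contains at most $k(3/K)^i$ of the numbers $\log|\lambda-c|$. This will hold for the current matrix and for all later ones.

In one round, divide each interval by equally spaced points $x_0,\dots,x_K$, including its endpoints, with spacing $d$. Apply Proposition 4.1 to all the circles of radii $e^{x_j}$ at once. If the resulting margin is $\sigma'\le1/m$, restrict all later perturbations to total norm at most $\sigma'^2$.

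The second difference of $x\mapsto J_0(\,\cdot\,;c,e^x)$ at $x_j$ is
$$\Delta_j=\sum_\lambda\big(d-\big|x_j-\log|\lambda-c|\big|\big)_+,\qquad 0<j<K.$$
If $\nu$ is the current bound on the count, then $\sum_j\Delta_j\le d\nu$. In the first $q+1$ rounds, $d\ge K^{-q-1}\log2$. So Lemma 5.1 lets us choose $j$ such that
$$\Delta_j\le d\nu/(K-1)+d/10$$
for the current matrix and all later ones.

The count in $(x_j-d/2,x_j+d/2)$ is then an integer at most $2\nu/(K-1)+1/5$, hence at most $3\nu/K$. Take this as the new interval. After $q+1$ rounds the count is zero. Let $A'$ be the final matrix and let $s=e^{x_j}$ for the last choice of $j$. The bound at the nodes of radius $2h$ comes from the first round.

On the annulus $\big|\log|z-c|-\log s\big|\le d/4$, the distance to the spectrum is admissible. The inequality $\|M^{-1}\|\le\|M\|^{k-1}/|\det M|$ bounds the resolvent there by $e^{kK^2}$. Its $p$th Fourier coefficient on $|z-c|=s$ thus has norm at most $e^{kK^2-|p|d/4}$. Since $md\ge K^{q+3}\log2$, the coefficients with $|p|\ge m/2$ have total norm at most $1$.

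The remaining trigonometric polynomial is bounded by $1+1/\sigma'$ at the $m$ nodes. By discrete Fourier inversion, so is each of its coefficients. The resolvent is therefore bounded on the whole circle by $1+m(1+1/\sigma')$. ∎

## 6. Breaking up clusters

We next need circles that each enclose few eigenvalues, even after the perturbation in Proposition 5.2.

For admissible $\varepsilon\le K^{-20}$, put $u(z)=\Phi_\varepsilon(B-z)$ and
$$d\mu=\frac{\Delta u}{2\pi}\,dA=\frac1\pi g_{B-z}(I,I)\,dA,$$
where $dA$ is area measure. The density is at most $k/(\pi\varepsilon^2)$ everywhere, and is $O(k\varepsilon^2|z|^{-4})$ for $|z|\ge4$. Since $u(z)-k\log|z|\to0$ at infinity, $\mu$ has mass $k$ and $u(z)=\int\log|z-\zeta|\,d\mu(\zeta)$.

Define the energy
$$\Psi(B)=\int u\,d\mu=\iint\log|z-\zeta|\,d\mu(z)\,d\mu(\zeta).$$
It lies between $k^2\log\varepsilon$ and $O(k^2)$.

With $\psi(x)=\log\max(2,x)-\log\max(1,x)$, put
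$$w(c,s)=J_\varepsilon(B;c,2s)-J_\varepsilon(B;c,s)=\int\psi(|\zeta-c|/s)\,d\mu(\zeta).$$
Writing $D(c,s)$ for a disc, we have
$$\mu(D(c,s))\log2\le w(c,s)\le\mu(D(c,2s)).\tag{3}$$
For $|c|,s\le\operatorname{poly}(K)$, Lemma 3.2 gives a fast computation of $w(c,s)$ to within $k/\operatorname{poly}(K)$.

**The $\theta$-tree.** Let $\theta=1/\operatorname{poly}(K)$, and start with a square of side at most $\operatorname{poly}(K)$ centred at $0$. Divide a square of centre $c$ and side $h$ into four if $w(c,2h)>2\theta k$. Leave it undivided if $w(c,2h)\le\theta k$. Between these values either choice is allowed.

By (3) and bounded overlap, $O(1/\theta)$ squares are divided in each generation. By the density bound, a divided square has $h\ge\varepsilon\sqrt\theta/4$. So there are $O(K)$ generations, and building the tree is fast.

**Lemma 6.1.** There are an absolute constant $\alpha>0$ and a number $b$, independent of $B$, such that $b-\alpha\Psi(B)$ can be computed fast to within $O(k^2K^{-11})$.

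*Proof.* Let $S=K^{13}$ and $H(x)=\int\psi(|z|)\psi(|z-x|)\,dA(z)$. The function $H$ is Lipschitz, vanishes for $x\ge4$, and has $\alpha:=H(0)>0$. We have
$$W(s):=s^{-2}\int w(z,s)^2\,dA(z)=\iint H(|\zeta-\zeta'|/s)\,d\mu(\zeta)\,d\mu(\zeta').$$
For all $y>0$, the Lipschitz bound gives $\int_y^\infty H(x)\,dx/x=-\alpha\log y+\text{const}+O(y)$. Since $\int|\zeta|\,d\mu=O(k)$, it follows that
$$\int_0^SW(s)\frac{ds}s=b-\alpha\Psi(B)+O(k^2/S).$$

The density bound gives $W(s)=O(k^2s^2/\varepsilon^2)$, so the range $s<\varepsilon/S$ may be omitted. Also $W$ is $O(k^2)$-Lipschitz in $\log s$, and the remaining range of $\log s$ has length $O(K)$. We use a Riemann sum with step $1/S$. It remains to compute each $W(s)$ to within $O(k^2/S)$.

Use a square grid of spacing $s/S$. On the cell containing $z$, the function $w^2$ varies by $O(k\mu(D(z,3s))/S)$. So the grid sum for $W(s)$ has error $O(k^2/S)$. Points with $w\le k/S$ contribute $O(k^2/S)$, because the corresponding grid sum of $w$ is $O(k)$.

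Build the $(2S)^{-1}$-tree from a square of side $16S$. If $w(z,s)>k/S$, then $z$ lies in this square, by the decay of $\mu$. Any square of the tree that contains $z$ and has side $h\ge2s$ satisfies $D(c,2h)\supset D(z,2s)$. By (3), it is divided.

So all relevant grid points lie in $O(S)$ known squares with side in $[2s,4s)$. Evaluate $w$ to within $k/S^2$ at the $O(S^3)$ grid points of those squares. ∎

**Lemma 6.2.** Let $r\ge2$, and let $U,V\in\mathbb C^{k\times r}$ be isometries such that
$$\|U^*(B-z_0)\|\le\varepsilon/100,\qquad \|(B-z_0)V\|\le\varepsilon/100.$$
Let $Z$ be the cyclic shift of order $r$, and put $X_1=UV^*$ and $X_2=UZV^*$. Then
$$\max_{t\in\mathbb C^2,\ |t|\le\varepsilon/100}\Psi(B+t_1X_1+t_2X_2)\ge\Psi(B)+\frac{10^{-7}r^2}{\log(800/\varepsilon)}.$$

*Proof.* **The Hessian of $\Psi$.** Along a complex line $B+tX$ we have $\Psi_t=2\int u_t\,d\mu$, where $d\mu=(2/\pi)u_{z\bar z}\,dA$. Differentiating again and integrating by parts gives
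$$\Psi_{t\bar t}=\frac4\pi\int(u_{t\bar t}u_{z\bar z}-|u_{t\bar z}|^2)\,dA=\int\operatorname{dist}_g(X,\mathbb CI)^2\,d\mu.\tag{4}$$
Here $g=g_{B+tX-z}$, and the second equality uses Lemma 3.1. These operations are justified because $u_t=O(|z|^{-1})$, while the complex Hessian of $u$ and its derivatives are $O(|z|^{-4})$, locally uniformly in $t$.

Now fix $t$ in the stated ball. Let $M=B+t_1X_1+t_2X_2-z$, and let $P,Q,g,\mu$ refer to this matrix. Put
$$P'=\varepsilon^2U^*PU,\qquad Q'=\varepsilon^2V^*QV,\qquad f(z)=\operatorname{tr}(I-P')+\operatorname{tr}(I-Q').$$
We have $0\le P',Q'\le I$. Let $\Omega=\{z:f(z)<r/4\}$.

**The integrand is large on $\Omega$.** For $z\in\Omega$, choose a unit vector $(a_1,a_2)$ such that $X=a_1X_1+a_2X_2$ is $g$-orthogonal to $I$. The matrix $Y=a_1I+a_2Z$ has $\|Y\|_F^2=r$ and $\|Y\|^2\le2$. Hence
$$\varepsilon^2g(X,X)=\operatorname{tr}(P'YQ'Y^*)\ge r-2f(z)\ge r/2.$$
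By Cauchy–Schwarz,
$$\operatorname{dist}_g(X_1,\mathbb CI)^2+\operatorname{dist}_g(X_2,\mathbb CI)^2\ge\frac r{2\varepsilon^2}\quad\text{on }\Omega.\tag{5}$$

**The set $\Omega$ has large mass.** We have $\partial_zQ=M^*PQ$ and $\partial_zP=PQM^*$. The matrices $M^*P^{1/2}$, $Q^{1/2}M^*$, $\varepsilon P^{1/2}$ and $\varepsilon Q^{1/2}$ are contractions. So $\varepsilon^2\partial_zP$ and $\varepsilon^2\partial_zQ$ have Frobenius norm at most $\varepsilon\|P^{1/2}Q^{1/2}\|_F=g(I,I)^{1/2}$. It follows that
$$|\nabla f|^2\le16r\,g(I,I),\qquad \int_\Omega|\nabla f|^2\,dA\le16\pi r\,\mu(\Omega).$$

On $|z-z_0|=\varepsilon/100$,
$$f\le\varepsilon^{-2}\big(\|U^*M\|_F^2+\|MV\|_F^2\big)\le r/100.$$
On $|z-z_0|=8$ we have $\sigma_{\min}(M)\ge1$, so $f\ge r$. Thus on every ray between these circles, $f$ varies by at least $r/5$ inside $\Omega$. Cauchy–Schwarz in the radial variable $s$ gives
$$\frac{r^2}{25}\le\log(800/\varepsilon)\int\mathbf 1_\Omega|\nabla f|^2\,s\,ds.$$
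Integrating over the angle, we obtain $\mu(\Omega)\ge r/(200\log(800/\varepsilon))$.

Together with (4) and (5), this shows that throughout the ball
$$\Psi_{t_1\bar t_1}+\Psi_{t_2\bar t_2}\ge\kappa:=\frac{r^2}{400\varepsilon^2\log(800/\varepsilon)}.$$
So $\Psi-\kappa|t|^2/2$ is subharmonic, and the maximum principle finishes the proof. ∎

**Proposition 6.3.** Let $k\ge K^5$ and $\varepsilon=\delta^{q+20}$. Given $A$, a fast computation finds $B$ with $\|B-A\|\le\delta/2$ and a partition of $[-4,4]^2$ into at most $K^4$ squares with admissible sides. For each square, with centre $c$ and side $h$:

(a) $J_{\varepsilon^2}(B;c,4h)-J_{\varepsilon^2}(B;c,2h)\le2k/K^2$.

(b) The average of $n_{\varepsilon/200}(B-z)$ over the $m$ nodes of $|z-c|=2h$ is at most $2k/K^4$.

*Proof.* Start with $B=A$, and put $r=\lceil k/K^4\rceil$. Build the $K^{-2}$-tree from $[-4,4]^2$, using the regularization parameter $\varepsilon^2$. It has $O(K^3)$ leaves, and they satisfy (a).

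For each leaf, visit the $K^4$ nodes of $|z-c|=2h$. Use Lemma 2.1 to find the left and right singular subspaces of $B-z$ below thresholds in $(\varepsilon/200,\varepsilon/100)$. If at every visited node one of them has dimension less than $r$, then (b) follows from Lemma 3.2(a), and we stop.

Otherwise Lemma 6.2 applies to the energy with parameter $\varepsilon$. The available gain is at least a constant times $k^2K^{-9}$. The identity $\Psi_t=2\int u_t\,d\mu$ shows that $\Psi$ is $O(k^2/\varepsilon)$-Lipschitz. Search a net of spacing $\varepsilon K^{-11}$ in the ball, using Lemma 6.1. The net has $O(K^{44})$ points, and we find a perturbation of norm at most $\varepsilon$ that raises $\Psi$ by at least $k^2K^{-10}$.

Update $B$ and start again. The range of $\Psi$ has length $O(k^2K)$, so there are at most $K^{12}$ updates. Their total norm is below $\delta/2$. ∎

## 7. Proof of Theorem 1

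**Proposition 7.1.** Let $k\ge K^5$. Given $A$, a fast computation finds $A'$ and $S$ such that $\|A'-A\|\le\delta$, $\|S^{\pm1}\|\le\delta^{-O(1)}$, and $S^{-1}A'S$ is block diagonal. Each block has order at most $k/K$ and norm at most $\|A'\|$.

*Proof.* Apply Proposition 6.3, and then Proposition 5.2 with $\eta=\varepsilon^3$. We may assume $\sigma\le1/m$. The resulting discs $D_j=D(c_j,s_j)$ cover the squares, and hence the spectrum of $A'$.

**Counting.** Let $\nu$ be the number of eigenvalues of $A'$ in $D(c,2h)$. Then
$$\nu\log2\le J_0(A';c,4h)-J_0(A';c,2h).$$
The first term is at most $J_{\varepsilon^2}(B;c,4h)+1$, by the Lipschitz bound for $\Phi_{\varepsilon^2}$.

At a node of $|z-c|=2h$, match the singular values of $A'-z$ and $B-z$ in order. They differ by at most $\varepsilon^3$, and the former are at least $\sigma$. Treating those of $B-z$ above and below $\varepsilon/200$ separately gives
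$$\Phi_0(A'-z)\ge\Phi_{\varepsilon^2}(B-z)-K^2n_{\varepsilon/200}(B-z)-1.$$
Average over the nodes. Lemmas 5.1 and 3.2 and Proposition 6.3(b) yield
$$J_0(A';c,2h)\ge J_{\varepsilon^2}(B;c,2h)-2k/K^2-2.$$
Proposition 6.3(a) now gives $\nu\log2\le4k/K^2+3$. Hence $\nu\le k/K$.

**Projectors.** We compute the spectral projector $P_j$ for $D_j$ by the sign iteration [13]. With $Y=(A'-c_j)/s_j$, put
$$G_p=(I+Y^p)(I-Y^p)^{-1}=\frac1p\sum_{t^p=1}(t+Y)(t-Y)^{-1}.$$
Its inverse is the same average over $t^p=-1$. So $\|G_p^{\pm1}\|=O(1/\sigma)$, and $G_{2p}=(G_p+G_p^{-1})/2$.

The summand is analytic and $O(1/\sigma)$ on an annulus of width proportional to $\sigma$. Therefore $G_p$ converges to $2P_j-I$ exponentially in $p\sigma$, and $O(K)$ doublings give the required accuracy.

Put $\Pi_j=P_j\prod_{i<j}(I-P_i)$. These are complementary spectral projectors of rank at most $k/K$. Each is a resolvent integral along arcs of the cleared circles, so $\|\Pi_j\|=O(K^4/\sigma)$.

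The nonzero singular values of a projector are at least $1$. So Lemma 2.1 applied to $\Pi_j\Pi_j^*$ gives an isometry $U_j$ onto its range. Take $S=(U_1\ U_2\ \cdots)$. Its inverse has block rows $U_j^*\Pi_j$, and the diagonal blocks are $U_j^*A'U_j$. ∎

For small blocks we use a simple version of Colbrook's discriminant argument [6], with Wilkinson's perturbation [16].

**Lemma 7.2.** Let $k<K^5$. In $\operatorname{poly}(K)$ bit operations one can diagonalize a matrix within $\delta$ of $A$, by a similarity $S$ with $\|S^{\pm1}\|\le\delta^{-O(1)}$.

*Proof.* Assume $k\ge2$. The discriminant $\operatorname{disc}B=\prod_{i<j}(\lambda_i-\lambda_j)^2$ is an integer polynomial in the entries of $B$, of degree less than $k^2$.

Round $A$ to $b=O(\log(k/\delta))$ bits. Add $t\operatorname{diag}(1,\dots,k)$, choosing $t\in2^{-b}\{0,\dots,k^2\}$ so that the discriminant is nonzero. This gives $B$ with $\|B-A\|\le\delta/4$ and $|\operatorname{disc}B|\ge2^{-bk^2}$. While $\|B\|\le2$, we also have $|\operatorname{disc}B|\le4^{k^2}$. Put $L=(b+2)k^2+1$ and $\eta=\delta/(4L)$.

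If all spectral projectors have norm at most $40/\eta$, stop. A matrix $S$ of unit eigenvectors then has $\|S\|\le\sqrt k$ and $\|S^{-1}\|\le40\sqrt k/\eta$.

Otherwise find an eigenvalue $\lambda$ whose projector has norm $\kappa\ge20/\eta$. Write the projector as $vw^*$ with $\|v\|=1$ and $w^*v=1$. Set
$$y=w-v,\qquad F=yv^*(B-\lambda)/\|y\|^2.$$
Then $\|F\|\le4/\sqrt{\kappa^2-1}\le\eta/4$. The vectors $v$ and $y$ are orthogonal right and left eigenvectors of $B+F$ for $\lambda$. So $p(t)=\operatorname{disc}(B+tF)$ vanishes at $t=1$.

By Jensen's formula and Parseval's identity, one of $k^2$ equally spaced points on $|t|=4$ has $|p(t)|\ge4|p(0)|$. Move to $B+tF$ for a nearly best such point, and round finely enough that the discriminant at least doubles in modulus. There are fewer than $L$ steps.

Throughout, the eigenvalue gaps are at least $e^{-\operatorname{poly}(K)}$, so $\operatorname{poly}(K)$ bits suffice. The eigenvalues come from the exact characteristic polynomial and a polynomial-time root finder [11]. The projectors come from Lagrange interpolation. ∎

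*Proof of Theorem 1.* Use the preceding results with an exponent $\tau'\in(\omega,\min(\tau,3))$. Let $K$ be the least power of two above $\max(n^{1/q},K_0\log(2/\delta))$, where $K_0$ is a large constant. Put $\delta_0=\min(\delta,1/K)$, and round $A$ with error at most $\delta/4$.

In each round, apply Proposition 7.1 or Lemma 7.2 to every current block. Use the tolerance $\delta_0/(4q\kappa)$, where $\kappa$ is the known bound on the condition number of the similarity accumulated so far. After $q$ rounds the matrix is diagonal.

Each round adds at most $\delta_0/(4q)$ to the backward error, and the blocks keep norm at most $3/2$. By induction, every tolerance is at least $\delta_0^{O(1)}$, with an exponent independent of $K$. For large $K_0$ the tolerances are therefore at least $e^{-K}$, as §2 requires. We obtain
$$\|A-V_0D_0V_0^{-1}\|\le\delta/2,\qquad \|V_0^{\pm1}\|\le\kappa_0=(n/\delta)^{O(1)}.$$

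Let $h$ be the largest power of two below $\delta/(20\kappa_0^2)$, and let $n'$ be a power of two in $[2n,4n)$. Round the diagonal of $D_0$ to $h\mathbb Z[i]$ and add $jh/n'$ to its $j$th entry. The entries are now at least $h/n'$ apart, and the added backward error is below $\delta/4$. Rounding $V_0$ to $O(\log(n/\delta))$ bits gives the required output.

The cost is $n^{\tau'}K^c$, with $c$ independent of $q$. Choose $q$ so that $c/q\le\tau-\tau'$. ∎

## 8. Proof of Theorem 2

We transfer the backward error from a companion matrix to a polynomial. This type of argument goes back to Van Dooren and Dewilde [15]. We include a proof because the loss must be polynomial in the degree.

The Taylor coefficients of $T$ have norms at most $\varrho^{-j}$. So for a suitable $d=O(\log(2/\delta))$, the interpolant $\sum_{j<d}A_jz^j$ at the $d$th roots of unity is within $\delta/4$ of $T$ on the closed unit disc, rounding included. Put $\beta=\delta/4$ and
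$$T_0(z)=\beta z^dI+\sum_{j<d}A_jz^j.$$

Let $e_1,\dots,e_d$ be the block columns of the identity of order $nd$. Let $Z$ be the block shift with $e_j^*Z=e_{j+1}^*$ for $j<d$ and $e_d^*Z=0$. The companion matrix of $T_0/\beta$ is
$$L=Z+e_da,\qquad a=-\beta^{-1}(A_0\ \cdots\ A_{d-1}).$$
After scaling, Theorem 1 gives $L+E=VDV^{-1}$ with $\|E\|\le\delta'$, where $\delta'$ is a sufficiently high fixed power of $\delta$.

Put $G=Z+E$. Since $\|Z\|\le1$,
$$\mathcal K=(G^{d-1}e_d\ \ \cdots\ \ Ge_d\ \ e_d)=I+O(d^2\delta').$$
Let $y=e_1^*\mathcal K^{-1}$, and let $W$ have block rows $y,yG,\dots,yG^{d-1}$. Then $W=I+O(d^3\delta')$ and $We_d=e_d$.

The first $d-1$ block rows of $W(L+E)=WG+e_da$ agree with those of $ZW$. Hence
$$L'=W(L+E)W^{-1}=Z+e_da',\qquad \|a'-a\|=O\big(d^3\delta'(1+\|L\|)\big).$$
Write $a'=(a_0'\ \cdots\ a_{d-1}')$ and define
$$\widetilde T(z)=\beta\Big(z^dI-\sum_{j<d}a_j'z^j\Big).$$
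By the choice of $\delta'$, we have $\|\widetilde T-T\|<\delta$ on the closed unit disc. The companion identities for $L'$ give
$$\det\widetilde T(z)=\beta^n\det(z-D),\qquad \widetilde T(z)^{-1}=\beta^{-1}yV(z-D)^{-1}V^{-1}e_d.$$

Take $\lambda_j=D_{jj}$. Let $v_j$ be the columns of $yV$, and let $w_j^*$ be the rows of $\beta^{-1}V^{-1}e_d$. Parts 1 and 2 follow from Theorem 1, and the cost is $n^\tau$ times a fixed power of $\log(2/\delta)$. Factors of $\log n$ are absorbed by working with a slightly smaller $\tau$.

If $|\lambda_j|\le1$, then $T(\lambda_j)$ is at distance less than $\delta$ from the singular matrix $\widetilde T(\lambda_j)$. So $\lambda_j\in\Lambda_\delta(T)$. The count in part 3 is the theorem of Bindel and Hood stated in §1, applied to the perturbation $\widetilde T-T$. ∎
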